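\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref,parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\epsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cJ}{\mathcal J}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title[Small eigenvalues of band matrices and localization]{Small eigenvalues of random band matrices, with an application to localization for discrete entries}
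\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a polynomial Wegner estimate for real symmetric block band matrices of width $W$ and size $N\le W^a$. The entries are i.i.d.\ and sub-Gaussian, and their law may be discrete. The proof passes to Schur complements on single blocks and controls the norm of the background that this produces.

We then show that, with high probability, every bulk eigenvector of such a matrix is exponentially localized on the scale $W^{2+\eps}$. This was known only for entries with a smooth positive density. Together with the known delocalization results, it places the localization transition at $W=N^{1/2+o(1)}$ for every sub-Gaussian entry law, in particular for random signs.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Small eigenvalues and Schur complements}
Divide the sites $1,\dots,N$, $N=nW$, into $n$ consecutive blocks of $W$ sites. Consider the real symmetric matrix
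\[
H=\begin{pmatrix}A_1&B_1&&\\ B_1^T&A_2&\ddots&\\ &\ddots&\ddots&B_{n-1}\\ &&B_{n-1}^T&A_n\end{pmatrix}
\]
with $W\times W$ blocks. We call it a \emph{chain}. Joining the last block to the first by one more matrix $B_n$ gives a \emph{ring}. We make one assumption.

{\bf (A)} {\it Up to the symmetry of the $A_j$, the entries of $\sqrt{3W}A_j$ and $\sqrt{3W}B_j$ are independent copies of a fixed sub-Gaussian variable $\xi$ with mean $0$ and variance $1$.}

How close can the spectrum of $H$ come to a given energy $E$? If $\xi$ has a bounded density, Wegner's estimate \cite{We} gives the answer. For general $\xi$ and a single block there is a theorem of Nguyen \cite{N}: for all $\gamma,B>0$ there is $\gamma'$ such that, for large $W$,
\be\label{eq:Ng}
\pr\big(\|(A_1+\Sigma)^{-1}\|>W^{\gamma'}\big)\le W^{-B}
\ee
for every deterministic real symmetric $\Sigma$ with $\|\Sigma\|\le W^\gamma$.

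Elgart and Schmidt \cite{ES} gave a scheme for passing from one block to many. Small eigenvalues can be detected on a small principal submatrix of the Green function. The inverse of that submatrix is a Schur complement, in which the random blocks appear unchanged on top of an independent background (\emph{size reduction}). The background has no a priori bound, so it must be brought under control (\emph{norm reduction}). For discrete laws the second step is essential, since bounds like \eqref{eq:Ng} fail for unrestricted $\Sigma$; see Rudelson's example in \cite{FV}. We show that three blocks of the chain perform the norm reduction themselves, with high probability. This gives our first result.

\begin{thm}\label{thm:wegner}
Assume {\bf (A)}. For all $a,D>0$ there is $A>0$ such that, for $W$ large, every chain with $N\le W^a$ and every $E\in[-2,2]$ satisfy
\[
\pr\big(\dist(E,\spec H)\le W^{-A}\big)\le W^{-D}.
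\]
\end{thm}

\subsection{Application to localization}
Numerical work \cite{CMI} and the supersymmetric analysis of Fyodorov and Mirlin \cite{FM} led to the conjecture that bulk eigenvectors of band matrices are localized on the scale $W^2$. There should then be a transition at $W\approx\sqrt N$, whatever the law of the entries.

\subsubsection{Previous results}
Delocalization for $W\ge N^{1/2+\eps}$ was proved by Yau and Yin \cite{YY} for a Gaussian model, and by Erd\H os and Riabov \cite{ER} for general entry laws.

On the localized side, Schenker \cite{S} bounded the localization length by $W^8$ for Gaussian entries. The exponent was lowered to $7$ in \cite{PSSS} and to $4$ in \cite{CS,CPSS}. Drogin \cite{D} reached the sharp scale $W^2$ for the chain above, provided that $\xi$ has a positive $C^2$ density $\phi$ with $(\log\phi)''$ bounded. Since then Fan and Zou \cite{FZ} have proved Poisson statistics in the Gaussian case, and Yin \cite{Y} has determined the localization scale of the block Anderson model.

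The proof in \cite{D}, like Schenker's, deforms the joint density of the entries. For singular laws, localization is known at each fixed $W$ \cite{KLS,MS}, but we know of no earlier bound on the localization length that is polynomial in $W$. Other entry laws, and the Bernoulli law in particular, form the first open question in \cite{D}.

\subsubsection{Localization for a general entry law}
Below, $|x-y|$ is the distance in the chain or the ring.

\begin{thm}\label{thm:main}
Assume {\bf (A)} and fix $a,D,\kappa,\eps>0$. Let $H$ be a chain or a ring with $N\le W^a$ and $W$ large. With probability at least $1-W^{-D}$, every normalized eigenvector $\psi$ of $H$ with eigenvalue in $[-2+\kappa,2-\kappa]$ has a center $x_\psi$ such that
\[
|\psi(x)|\le C\exp\big(-|x-x_\psi|/W^{2+\eps}\big)\quad\text{for all }x.
\]
Here $C$ is an absolute constant.
\end{thm}

The proof is a second use of size reduction. We take the Schur complement onto pairs of blocks placed about $W^{2-\eps}$ sites apart. There are only $W^{O(\eps)}$ such pairs in the relevant volume, and up to a negligible error the hopping between them has rank $W^{O(\eps)}$. Because the pairs are few, their entries can be given a Gaussian component. Because the rank is small, Schenker's fluctuation argument can be run in a space of dimension $W^{O(\eps)}$, where polynomial losses do no harm.

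Besides \eqref{eq:Ng}, we use two substantial known results: the local laws of \cite{ER} and \cite{BHY}. They are stated as Theorems \ref{thm:ER} and \ref{thm:BHY}.

\subsubsection{Examples}
$\bullet$ Random signs. Theorem \ref{thm:main} applies to $\xi=\pm1$. On the ring, bulk eigenvectors are therefore localized for $N^\eps\le W\le N^{1/2-\eps}$, while they are delocalized for $W\ge N^{1/2+\eps}$ by \cite{ER}. In particular, the exponent $2$ cannot be lowered.

$\bullet$ Other laws. No symmetry or regularity of $\xi$ is needed. Centered and normalized biased coins, uniform variables and singular continuous laws of bounded support are all covered.

We do not treat the spectral edges or triangular $B_j$. Unlike \cite{D}, we lose a factor $W^\eps$.

\subsection{Paper's organization}
Theorem \ref{thm:wegner} is proved in Section \ref{sec:wegner} and Theorem \ref{thm:main} in Section \ref{sec:main}. The latter rests on an estimate for one pair of blocks, Proposition \ref{prop:cell}, which occupies Section \ref{sec:cell}. Three auxiliary lemmas are proved in Section \ref{sec:proofs}.

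\section{Proof of Theorem \ref{thm:wegner}}\label{sec:wegner}

\subsection{Notation}
Throughout, $W$ is large. Constants $C,c>0$ may depend on the law of $\xi$ and on the fixed parameters. An event is \emph{overwhelming} if its probability exceeds $1-W^{-D}$ for every fixed $D$. For instance, $\|A_j\|,\|B_j\|\le C$ overwhelmingly.

For a set $I$ of blocks, $H_I$ is the principal submatrix on $I$ and $G_I=(H_I-E)^{-1}$. We write $F(i,j)$ for the $W\times W$ blocks of a matrix $F$, $F_{xy}$ for its entries, and $\av F$ for its normalized trace. The Euclidean norm of a vector is $|v|$.

We use the Kolmogorov--Rogozin inequality \cite{Ro} in the following form. Suppose that the $Y_i$ are independent, and that at least $k$ of them give probability at most $1-c$ to every interval of length $\delta$. Then
\be\label{eq:KR}
\sup_s\pr\Big(\Big|\sum_iY_i-s\Big|\le R\Big)\le\frac{CR}{\delta\sqrt k},\qquad R\ge\delta .
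\ee

\subsection{Proof of Theorem \ref{thm:wegner}}
The norm reduction is the following assertion, in which $\Sigma$ is unrestricted.

\begin{lemma}\label{lem:reset}
Let $H$ be a chain of three blocks and $|E|\le3$. Let $\Sigma$ be a deterministic real symmetric matrix supported on the first block. Suppose that all principal submatrices of $M=H-E+\Sigma$ are almost surely invertible. Then
\[
\pr\big(\|M^{-1}(3,3)\|>W^5\big)\le CW^{-1/8},
\]
with $C$ independent of $\Sigma$.
\end{lemma}

For all but countably many $E\in[-3,3]$, every principal submatrix of $H-E$ is almost surely invertible. Take such an $E$, fix $B>0$, and put $p=\lceil9B\rceil$. The matrices $g_j=G_{[1,j]}(j,j)$ satisfy
\[
g_j=(A_j-E-B_{j-1}^Tg_{j-1}B_{j-1})^{-1},\qquad g_0=0 .
\]
Condition on $H_{[1,j-3]}$ and $B_{j-3}$. By Lemma \ref{lem:reset}, the event $\|g_j\|>W^5$ then has probability at most $CW^{-1/8}$. We apply this to $j,j-3,j-6,\dots$, or use $g_0=0$ if $j\le3p+3$. Outside an event of probability $W^{-B}$, we find $i\in[j-3p-3,j]$ with $\|g_i\|\le W^5$.

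From each of these boundedly many $i$, at most $3p+3$ conditional applications of \eqref{eq:Ng} lead to $j$. Hence $\pr(\|g_j\|>W^{\gamma})\le CW^{-B}$ for some $\gamma=\gamma(B)$ that does not depend on $j$. The same holds for $\tilde g_j=G_{[j,n]}(j,j)$. The diagonal blocks of $(H-E)^{-1}$ are
\[
(A_j-E-B_{j-1}^Tg_{j-1}B_{j-1}-B_j\tilde g_{j+1}B_j^T)^{-1}.
\]
One more application of \eqref{eq:Ng} therefore gives
\be\label{eq:trace}
\pr\big(|\Tr(H-E)^{-1}|>NW^{\gamma'}\big)\le CNW^{-B}.
\ee

Now take any $E\in[-2,2]$, and let $E'$ be an independent Cauchy variable with center $E$ and scale $\eta=W^{-A}$. Given $H$, the variable $\Tr(H-E')^{-1}$ is again Cauchy, with scale $\im\Tr(H-E-\ii\eta)^{-1}$; see, e.g., \cite{AW}. If $\dist(E,\spec H)\le\eta$, this scale is at least $1/(2\eta)$. In that case, with probability at least $1/3$, both $|E'-E|\le1$ and $|\Tr(H-E')^{-1}|\ge1/(2\eta)$. The theorem follows from \eqref{eq:trace} at $E'$, with $B=D+a+1$ and $A=a+\gamma'+1$. \qed

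\begin{proof}[Proof of Lemma \ref{lem:reset}]
We use compressible vectors and decoupling, as in \cite{RV1,CTV,V}. The point is that only the rows in blocks $2$ and $3$ are needed, and these do not involve $\Sigma$.

For $j=2,3$, let $U_j$ be the set of sites in block $j$ and its neighbors. Call $v\in\R^{U_j}$ \emph{spread} if at least $c_1W$ of its coordinates have modulus at least $c_1|v|/\sqrt W$. Let $\Pi$ be the projection onto block $j$ with at most two sites deleted.

For a fixed unit vector $v$, the vector $\Pi Hv$ is a linear image of the copies of $\xi$. This linear map has Hilbert--Schmidt norm at least $1/2$ and operator norm at most $W^{-1/2}$. The small ball bound of \cite{RV2} gives $\pr(|\Pi(H-E)v|\le1/4)\le2e^{-cW}$. The unit vectors that are not spread have a $10c_1$-net of cardinality $\exp(Cc_1\log(1/c_1)W)$. So for small $c_1$, the following event $\mathcal O$ has probability at least $1-e^{-cW}$: we have $\|H\|\le C$, and for all such $j$ and $\Pi$, every $v\in\R^{U_j}$ with $|\Pi(H-E)v|\le|v|/8$ is spread.

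Fix a site $x$ in block $j\in\{2,3\}$. Delete row and column $x$ from $M$, invert, and restrict the result to $U_j\setminus\{x\}$. Call this matrix $Q$. Let $h$ be the off-diagonal part of row $x$. Then $Q$ is independent of $(h,H_{xx})$, and
\be\label{eq:col}
(M^{-1}e_x)\big|_{U_j}=\frac{e_x-Qh}{H_{xx}-E-h^TQh}.
\ee
On $\mathcal O$, each column $Qe_y$ is spread, because it solves the homogeneous equations in all rows of block $j$ other than $x,y$. Row $y$ itself, for $y$ in block $j$, gives $\|Q\|\ge c$. The largest column of $Q$ has $c_1W$ entries of modulus at least $c\|Q\|/W$. By symmetry, $Q$ then has $c_1W$ columns that each contain $c_1W$ entries of modulus at least $\beta:=c\|Q\|W^{-3/2}$.

Fix $H_{xx}$ and a matrix $Q$ with these properties. A random choice shows that the indices can be split into two sets so that $cW$ rows of the off-diagonal block $Q_{12}$ each contain $cW$ entries of modulus at least $\beta$. Write $\sqrt{3W}h=(\zeta_1,\zeta_2)$ accordingly, and let primes denote independent copies. Two applications of the Cauchy--Schwarz inequality give
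\[
\pr\big(|H_{xx}-E-h^TQh|\le\beta/(3W)\big)^4
\le\pr\big(|(\zeta_1-\zeta_1')^TQ_{12}(\zeta_2-\zeta_2')|\le2\beta\big).
\]
By \eqref{eq:KR}, each of the $cW$ selected coordinates of $Q_{12}(\zeta_2-\zeta_2')$ has modulus at least $\beta$, except with probability $CW^{-1/2}$. By Markov's inequality, half of them do so simultaneously, with a similar exceptional probability. A second use of \eqref{eq:KR} bounds the right side by $CW^{-1/2}$. With \eqref{eq:col} we obtain
\be\label{eq:onecol}
\pr\big(\mathcal O,\ \big|(M^{-1}e_x)|_{U_3}\big|\ge c_1W^{9/2}\big)\le CW^{-1/8},\qquad x\in U_3 .
\ee

Finally, suppose that $\mathcal O$ holds and $\|M^{-1}(3,3)\|>W^5$. There is a unit vector $y$ on block $3$ for which $v=(M^{-1}y)|_{U_3}$ has $|v|>W^5$. The rows of block $3$ show that $v$ is spread. Since $v(x)=y^TM^{-1}e_x$, the event in \eqref{eq:onecol} occurs for at least $c_1W$ sites $x$. Markov's inequality finishes the proof.
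\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $c_0\in(0,1/100]$ be the absolute constant fixed after Lemma \ref{lem:meso}. It suffices to take $\eps<c_0/2000$ and to prove the theorem with $105\eps$ in place of $\eps$. Set
\begin{gather*}
t=W^{-c_0},\qquad b=\lfloor W^{1-\eps}\rfloor,\qquad \eta_0=W^{-2+4\eps},\qquad r=\lceil W^{5\eps}\rceil,\\
\delta=r^{-10},\qquad K=r^{21},\qquad n_0=2K+(K-1)b+1\asymp W^{1+104\eps}.
\end{gather*}
On a ring, let $d(x,y)$ be the distance between the blocks of $x$ and $y$, divided by $n_0$. Put
\[
\|F\|_*=\max_{x,y}W^{\eps d(x,y)}|F_{xy}|.
\]

\begin{prop}\label{prop:ring}
Fix an integer $q\ge2$, and let $H$ be a ring of $qn_0$ blocks. Uniformly in $|E|\le2-\kappa$,
\[
\pr\big(\|(H-E)^{-1}\|_*\le W^{117\eps}\big)\ge1-CW^{-\eps}.
\]
\end{prop}

\paragraph{\it Reduction to one ring}
We first deduce the theorem, by the two-box argument of multiscale analysis \cite{vDK}. Restrictions of $H$ to disjoint intervals of blocks are independent. Condition on one of them and apply Theorem \ref{thm:wegner} to the other. We obtain $A$ such that the following holds with probability $1-W^{-D-1}$: no $\lambda\in[-2+\kappa,2-\kappa]$ is within $W^{-A}/2$ of the spectra of two disjoint intervals.

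Choose $q$ with $\eps(q/2-1)\ge A+4$. Cut the system into consecutive boxes of $qn_0$ blocks and one shorter remainder. Close each box into a ring by an auxiliary independent matrix. Call the box \emph{$E$-good} if this matrix has norm at most $C$ and the ring satisfies the bound in Proposition \ref{prop:ring}. By a Neumann series, the bound persists up to a factor $2$ for $|\lambda-E|\le W^{-4}$. Different boxes are independent. So for a large constant $p$, with probability $1-W^{-D-1}$, any $p$ consecutive boxes include an $E$-good one, for every $E$ in a $W^{-4}$-net of $[-2+\kappa,2-\kappa]$. We also assume $\|H\|\le C$.

Let $H\psi=\lambda\psi$, let $E$ be the nearest point of the net, and write $\psi_j$ for the part of $\psi$ in block $j$. The restriction of $\psi$ to a box solves the equation of the corresponding ring, up to sources in the two end blocks. If $i$ is the middle block of an $E$-good box, it follows that
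\be\label{eq:mid}
|\psi_i|\le W^{-A-1}\max\{|\psi_l|:\ l\text{ in or next to the box}\}.
\ee
Put $R=(p+3)qn_0$. If some interval of at most $2R$ blocks has spectrum within $W^{-A}/2$ of $\lambda$, let $j_0$ be one of its blocks. Otherwise choose $j_0$ arbitrarily.

Let $|j-j_0|>3R$. On each side of $j$, choose the middle of a good box lying within distance $R-1$ of $j$, or else an end of the chain within that distance. The interval between these two points has Green function of norm at most $2W^A$ at $\lambda$. Together with \eqref{eq:mid}, this gives $|\psi_j|\le e^{-1}\max_{|l-j|\le R}|\psi_l|$. By iteration, $|\psi_j|\le e^{3-|j-j_0|/R}$. Since $RW\le W^{2+105\eps}$, the theorem follows. It remains to prove Proposition \ref{prop:ring}.

\paragraph{\it Smoothing}
Divide the ring into $q$ \emph{arcs} of $n_0-1$ blocks, separated by single blocks. Each arc has the form
\[
S_1,\,I_1,\,S_2,\,\dots,\,I_{K-1},\,S_K,
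\]
where a \emph{cell} $S_i$ has two blocks and a \emph{link} $I_i$ has $b$ blocks. The ring has $L=qn_0W\asymp W^{2+104\eps}$ sites.

As in \cite{EYY}, we construct $\hat\xi=\sqrt{1-t}\,\xi'+\sqrt t\,g$, with $g$ standard Gaussian, whose first three moments are those of $\xi$ and whose fourth moment differs by $O(t)$. For this, let $\xi'$ be a mixture of $\xi$ and a standardized two-point variable with third moment $2\E\xi^3$, the latter having weight $(1-t)^{-3/2}-1$. Define $\hat H$ by using $\hat\xi$ instead of $\xi$ in all diagonal entries and in all entries with both indices in one cell. This changes $O(W^{2+105\eps})$ entries. We will show that
\be\label{eq:smooth}
\pr\big(\|(\hat H-E)^{-1}\|_*\le W^{115\eps}\big)\ge1-CW^{-\eps}.
\ee

Proposition \ref{prop:ring} follows from \eqref{eq:smooth} by four moment comparison \cite{TV,EYY}. Fix an integer $p$ with $L^2\le W^{2p\eps}$. Fix a smooth $F:\R\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. With $G=(H-E)^{-1}$, set
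\[
\Psi(H)=F\Big(\sum_{x,y}\big(W^{\eps d(x,y)-116\eps}G_{xy}\big)^{2p}\Big),
\]
and $\Psi=0$ where $H-E$ is singular. This is a smooth function. It equals $1$ if $\|G\|_*\le W^{115\eps}$, and on its support $\|G\|_*\le2W^{116\eps}$.

Let $\partial$ be the derivative in one entry of the band. The triangle inequality for $d$ gives $\|\partial^jG\|_*\le C\|G\|_*^{j+1}$. H\"older's inequality then gives $|\partial^j\Psi|\le CW^{117\eps j}$ everywhere, for $j\le5$. Replacing the entries one at a time and expanding to fourth order, we find
\[
|\E\Psi(H)-\E\Psi(\hat H)|\le CW^{2+105\eps}W^{585\eps}\big(tW^{-2}+W^{-5/2}\big)\le W^{-\eps}.
\]

From now on $H$ denotes the smoothed ring. Its diagonal entries have densities bounded by $W$. Wegner's estimate shows that
\be\label{eq:crude}
\pr\big(\|F^{-1}\|>W^{10}\big)\le W^{-6}
\ee
for any real symmetric $F$ of size at most $L$ that is the sum of such a random diagonal and an independent matrix. In particular, with probability $1-W^{-3}$, the Green functions of the ring and of all its intervals have norm at most $W^{10}$.

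\paragraph{\it Reduction to one arc}
Let $m(z)$ be the Stieltjes transform of the semicircle law on $[-2,2]$. We use the following case of the single-resolvent local law of Erd\H os and Riabov.

\begin{thm}[\cite{ER}]\label{thm:ER}
Let $T$ be a ring of $b$ blocks. Suppose that its band entries are independent up to symmetry, centered, of variance $1/(3W)$, and that each moment of $\sqrt WT_{xy}$ is uniformly bounded. Let $z=E+\ii\eta$ with $|E|\le2-\kappa$ and $\eta_0\le\eta\le1$, and put $\ell=W\eta^{-1/2}$. For fixed $\tau,D>0$, overwhelmingly,
\[
|(T-z)^{-1}_{xy}-m(z)\delta_{xy}|\le W^\tau(\ell\eta)^{-1/2}(1+|x-y|/\ell)^{-D}\quad\text{for all }x,y.
\]
\end{thm}

In particular, the entries are smaller than any power of $W$ beyond a distance of $W^{\eps/2}\eta^{-1/2}\ll b$ blocks. Close the $b$ blocks around a site $x$ into a ring $T$, and cut off $(T-z)^{-1}e_x$ at that distance. The result solves $(H'-z)f=e_x$ up to a negligible error, for every real symmetric $H'$ that has the same columns as $H$ within that distance of $x$. Hence, overwhelmingly, all such $H'$ satisfy
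\be\label{eq:local}
|(H'-z)^{-1}_{xx}-m(z)|\le W^{\eps/2}(W\sqrt\eta)^{-1/2}\le W^{-\eps/2}.
\ee

The average of the Gaussian parts of the diagonal entries is a Gaussian variable $\bar g$, and $H-\bar g$ is independent of it. Its standard deviation is $\varsigma=(t/(3WL))^{1/2}\ge W^{-8/5}$. On $[-\varsigma\log W,\varsigma\log W]$ its density changes by at most a factor $2$ over a distance $\eta_0$. For $\eta\le\eta_0$ we therefore have
\[
\pr\big(\dist(E,\spec H)\le\eta\big)\le\frac{C\eta}{\eta_0}\,\E\Tr\mathbf 1(|H-E|\le\eta_0)+W^{-1}\le C\eta L+W^{-1},
\]
where the last step uses \eqref{eq:local}. Take $\eta=W^{-\eps}/L$. By \eqref{eq:local}, the spectral measure of each $e_x$ gives mass at most $Cs$ to $[E-s,E+s]$ for $s\ge\eta_0$. So with probability $1-CW^{-\eps}$,
\be\label{eq:entry}
\max_{x,y}|(H-E)^{-1}_{xy}|\le C(\eta_0/\eta+\log W)\le CW^{109\eps}.
\ee

For an interval of blocks let $e(i,j)=\|G_{[i,j]}(i,j)\|$, with $e=1$ for the empty interval.

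\begin{prop}\label{prop:arc}
If $[i,j]$ is an arc, then $\pr(e(i,j)>W^{-100})\le CW^{-\eps}$.
\end{prop}

When all Green functions are bounded by $W^{10}$ and $\|H\|\le C$, the resolvent identity gives
\begin{align*}
e(i,j)&\le CW^{10}\,e(i,l-1)\,e(l+1,j),\qquad i\le l\le j,\\
\|(H-E)^{-1}(i,j)\|&\le CW^{20}\big(e(i+1,j-1)+e(j+1,i-1)\big).
\end{align*}
The last two terms correspond to the two ways around the ring. If $d(x,y)\ge5$, each way contains at least $d(x,y)-3$ arcs together with their separating blocks. Splitting at those blocks and using Proposition \ref{prop:arc}, we get
\[
|(H-E)^{-1}_{xy}|\le W^{51-90(d(x,y)-3)}\le W^{-d(x,y)} .
\]
For $d(x,y)<5$ we use \eqref{eq:entry}. This proves \eqref{eq:smooth}, and we turn to Proposition \ref{prop:arc}.

\paragraph{\it Size reduction}
Restrict $H-E$ to an arc and take its Schur complement onto the cells. The result is block tridiagonal, with $2W\times2W$ blocks. Its diagonal blocks are $X_i+\Sigma_i$, where $X_i=H_{S_i}$, and $\Sigma_i$ consists of $-E$ and the contributions of the adjacent links. The matrix $\Sigma_i$ is \emph{split}, meaning that it does not couple the two blocks of $S_i$. The $(i,i+1)$ block maps the first block of $S_{i+1}$ to the second block of $S_i$. Up to sign and two bounded factors, it is the end-to-end block of $G_{I_i}$.

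\begin{lemma}\label{lem:rank}
With probability $1-W^{-5}$, the $(i,i+1)$ block is within $W^{-200}$ in norm of a matrix of rank at most $r$.
\end{lemma}

Let $\Gamma_i$ be the truncation of this block to its $r$ largest singular values. Write $m=m(E+\ii0)$ and $\omega_0=\frac23m$, so that $\im\omega_0\ge c$. For a real symmetric $2W\times2W$ matrix $\Sigma$, put
\[
\Delta(\Sigma)=\big|\av{(\Sigma-\omega_0)^{-1}}-m\big| .
\]
Smallness of $\Delta(\Sigma_i)$ will ensure that $X_i+\Sigma_i$ has a positive density of states at zero.

\begin{lemma}\label{lem:regular}
For $1<i<K$ we have $\pr(\Delta(\Sigma_i)>Ct^{1/10})\le Ct^{1/10}$.
\end{lemma}

The next statement says that the amplitude transmitted by a cell can be rescaled at a small cost, without changing what the cell reflects towards the next one.

\begin{prop}\label{prop:cell}
There is $c_*=c_*(\kappa)>0$ with the following property. Let $\Sigma$ be deterministic, real symmetric and split, with $\|\Sigma\|\le W^{31}$ and $\Delta(\Sigma)\le c_*$. Let $u\ne0$ be a vector on the first block. Let $\cV$ be a space of vectors on the second block, with $\dim\cV\le r$. Put $M=X+\Sigma$, where $X$ is distributed as $X_i$, and define
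\[
Q(v,v')=v^TM^{-1}v',\qquad f(v)=v^TM^{-1}u\qquad(v,v'\in\cV).
\]
Then the total variation distance between the laws of $(Q,f)$ and $(Q,(1+\delta)f)$ tends to $0$ as $W\to\infty$, uniformly in $E,\Sigma,u,\cV$.
\end{prop}

\paragraph{\it Fluctuations}
We follow Schenker's method \cite{S}, conditioning on directions as in \cite{D}. Fix all entries other than the $X_i$. At a cost of $CW^{-\eps}$ in probability, we may assume that the bounds of Lemmas \ref{lem:rank} and \ref{lem:regular} hold for every $i$, and that $\|\Sigma_i\|,\|\Gamma_i\|\le CW^{10}$.

Let $\cJ$ be the Schur complement with its off-diagonal blocks replaced by the $\Gamma_i$. Let $\cJ_i$ be its restriction to the first $i$ cells. By \eqref{eq:crude}, with probability $1-W^{-5}$ the inverses of all $\cJ_i$ and of the true Schur complement are bounded by $W^{10}$. On this event, $\cJ^{-1}$ differs from the true Green function on the cells by at most $CW^{-180}$. It thus suffices to bound $\cJ^{-1}(K,1)$, where the indices now refer to cells. We may assume that no $\Gamma_i$ vanishes.

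Fix a unit vector $u_1$ on the first block of $S_1$. Set $Q_1=0$ and
\[
M_i=X_i+\Sigma_i-Q_i,\qquad Q_{i+1}=\Gamma_i^TM_i^{-1}\Gamma_i,\qquad u_{i+1}=-\Gamma_i^TM_i^{-1}u_i .
\]
Block elimination gives $\cJ_i^{-1}(i,i)=M_i^{-1}$ and $\cJ_i^{-1}(i,1)u_1=M_i^{-1}u_i$. On the event above, therefore,
\be\label{eq:apriori}
\|Q_i\|\le CW^{30},\qquad |u_K|\le CW^{20},\qquad |\cJ^{-1}(K,1)u_1|\le W^{10}|u_K| .
\ee
Both $Q_i$ and $u_i$ are supported on the first block of $S_i$, and $u_i\ne0$ almost surely. Since $Q_i$ has rank at most $r$, we have $\Delta(\Sigma_i-Q_i)\le\Delta(\Sigma_i)+Cr/W\le c_*$ for $1<i<K$.

Put $s_i=(Q_i,u_i/|u_i|)$ and $\alpha_i=\log(|u_{i+1}|/|u_i|)$. The pair $(s_{i+1},\alpha_i)$ is a function of $s_i$ and $X_i$. Hence, given all the $s_i$, the $\alpha_i$ are independent, and the law of $\alpha_i$ depends only on $(s_i,s_{i+1})$. Call step $i$ \emph{good} if this law is within total variation distance $1/2$ of its translate by $\log(1+\delta)$. Such a law gives mass at most $3/4$ to each interval of length $\delta/2$.

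Apply Proposition \ref{prop:cell} with $\Sigma=\Sigma_i-Q_i$ and $\cV=\ran\Gamma_i$. Given $s_1,\dots,s_i$ with $\|Q_i\|\le CW^{30}$, a step $1<i<K$ is good with probability $1-o(1)$. By \eqref{eq:apriori} and Azuma's inequality, at least $K/2$ steps are good with probability $1-2W^{-5}$. We apply \eqref{eq:KR} conditionally to $\log|u_K|=\sum_i\alpha_i$ and obtain
\[
\pr\big(W^{-120}\le|u_K|\le CW^{20}\big)\le\frac{C\log W}{\delta\sqrt K}+2W^{-5}\le W^{-\eps}.
\]
By \eqref{eq:apriori}, $|\cJ^{-1}(K,1)u_1|\le W^{-110}$ with probability $1-CW^{-\eps}$. Finally, choose $u_1$ uniformly on the unit sphere of $\R^W$. For any matrix $F$ we have $|Fu_1|\ge W^{-2}\|F\|$ with probability $1-CW^{-3/2}$. This proves Proposition \ref{prop:arc}, and with it Theorem \ref{thm:main}. \qed

\section{Proof of Proposition \ref{prop:cell}}\label{sec:cell}

\paragraph{\it Norm reduction}
The background $\Sigma$ may be large. In the spirit of \cite{ES}, we use it only through a bounded resolvent, and measure vectors in the norm
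\[
|y|_\Sigma=|(\Sigma-\ii)^{-1}y| .
\]

\begin{lemma}\label{lem:meso}
Let $Y$ be a real symmetric $\nu\times\nu$ matrix, $\nu\in\{W,2W\}$. Suppose that the $\sqrt\nu\,Y_{ij}$, $i\le j$, are independent, centered and uniformly sub-Gaussian, with variance $s^2\in[\frac14,1]$ for $i<j$. Let $\Sigma$ be any deterministic complex symmetric matrix with $\im\Sigma\le0$. For $|w|\le2$ and $\im w>0$, put $G=(Y+\Sigma-w)^{-1}$ and $\omega=w+s^2\E\av G$. Then for real $y,y'$,
\[
\E\big|y^T\big(G-(\Sigma-\omega)^{-1}\big)y'\big|\le C(\im w)^{-C_0}W^{-1/3}\,|y|_\Sigma|y'|_\Sigma ,
\]
where $C_0$ is an absolute constant.
\end{lemma}

We fix $c_0$ so small that $C(\im w)^{-C_0}W^{-1/3}\le W^{-1/4}$ for $\im w\ge t^2$ and large $W$. Since $|e_x|_\Sigma\le1$, such $w$ satisfy
\be\label{eq:pastur}
\E\big|\av G-\av{(\Sigma-\omega)^{-1}}\big|\le W^{-1/4}.
\ee

To reach smaller scales we use a case of the isotropic law of Bourgade, Huang and Yau. A GOE matrix of variance $\sigma^2$ has off-diagonal variance $\sigma^2$ and diagonal variance $2\sigma^2$. For a fixed small $\rho>0$, let
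\[
\mathcal D=\{w:\ |\re w|\le\rho,\ t^2\le\im w\le1\}.
\]

\begin{thm}[{\cite[Section 2]{BHY}}]\label{thm:BHY}
Let $M_0$ be a deterministic real symmetric $\nu\times\nu$ matrix, $\nu=2W$. Suppose that $\|M_0\|\le\nu^C$ and $\im\av{(M_0-w)^{-1}}\asymp1$ on $\mathcal D$. Let $M_1-M_0$ be a GOE matrix of variance $t/(4\nu)$, and fix $\tau>0$. For $\nu^{2\tau-1}\le\eta\le1/2$, the solution in the upper half-plane of $w=\ii\eta+\frac t4\av{(M_0-w)^{-1}}$ lies in $\mathcal D$. For each deterministic real $y$, overwhelmingly,
\[
\big|y^T(M_1-\ii\eta)^{-1}y-y^T(M_0-w)^{-1}y\big|\le\frac{\nu^\tau}{\sqrt{\nu\eta}}\,\im y^T(M_0-w)^{-1}y .
\]
\end{thm}

Set $\eta_1=r^3/W$, $\sigma=1/(W\log^2W)$ and $\cY=\R u\oplus\cV$. The Gaussian component of $X$ allows us to write
\[
M=M_1+\Xi,\qquad M_1=M_0+\Xi_0,\qquad M_0=Y+\Sigma,
\]
with $Y,\Xi_0,\Xi$ independent. Here $\Xi_0$ and $\Xi$ are GOE matrices of variances $t/(8W)$ and $\sigma^2$, and $Y$ is as in Lemma \ref{lem:meso}, with $s^2=\frac23+O(t)$.

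\paragraph{\it The spectrum of $M_1$ near zero}
We claim that $|\omega|\le C$ and $\im\omega\ge c$ for $w\in\mathcal D$, if $\rho$ and $c_*$ are small. Put
\[
F(\zeta)=\zeta-s^2\av{(\Sigma-\zeta)^{-1}},\qquad R=(\Sigma-\omega)^{-1},\qquad R_0=(\Sigma-\omega_0)^{-1}.
\]
By \eqref{eq:pastur}, $F(\omega)=w+O(W^{-1/4})$ has positive imaginary part. This means $s^2\av{|R|^2}\le1$, and hence $|\omega|\le C$. Likewise $|F(\omega_0)|\le c_*$, so $s^2\av{|R_0|^2}\le1+Cc_*$. Now
\[
F(\omega)-F(\omega_0)=(\omega-\omega_0)\big(1-s^2\av{RR_0}\big).
\]
Since $|R-\overline{R_0}|\ge\im R_0$, we have
\begin{align*}
\re\big(1-s^2\av{RR_0}\big)&=1-\tfrac{s^2}2\av{|R|^2+|R_0|^2}+\tfrac{s^2}2\av{|R-\overline{R_0}|^2}\\
&\ge-Cc_*+\tfrac{s^2}2\av{\im R_0}^2\ge c .
\end{align*}
Thus $|\omega-\omega_0|\le C(|w|+c_*)$. This proves the claim for $\im w\le\rho$. For larger $\im w$ we use $\im\omega\ge\im w$.

It follows that $\im R\asymp(\Sigma^2+1)^{-1}\asymp\im R_0$ as quadratic forms. Choose a basis of $\cY$ that is orthonormal for $|\cdot|_\Sigma$. Apply Lemma \ref{lem:meso} to pairs of basis vectors, and \eqref{eq:pastur} to the trace, on a unit hyperbolic net of $\mathcal D$. The net has $O(t^{-2})$ points, and $t^{-2}r^4W^{-1/4}\to0$. By the inequalities of Markov and Harnack, with probability $1-o(1)$,
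\[
\im\av{(M_0-w)^{-1}}\asymp1,\qquad \im y^T(M_0-w)^{-1}y\asymp|y|_\Sigma^2\qquad(w\in\mathcal D,\ y\in\cY).
\]
Next apply Theorem \ref{thm:BHY} with $\tau=\eps$, at dyadic $\eta$. We use it for the coordinate vectors, and for sums and differences of the basis vectors of $\cY$. The resulting error on all of $\cY$ is at most $CrW^\eps r^{-3/2}|y|_\Sigma^2=o(|y|^2_\Sigma)$. So with probability $1-o(1)$ we have $\|M_1-\Sigma\|\le C$ and
\be\label{eq:flat}
\im\av{(M_1-\ii\eta)^{-1}}\le C,\qquad \im y^T(M_1-\ii\eta)^{-1}y\asymp|y|_\Sigma^2
\ee
for all $\eta_1\le\eta\le1/2$ and $y\in\cY$. We fix such an $M_1$.

Let $P$ be the spectral projection of $M_1$ onto $[-C_1\eta_1,C_1\eta_1]$, with $C_1$ a large constant. Let $k$ be its rank. Let $G_1$ be the inverse of $M_1$ on $\ran(1-P)$, extended by zero. Dyadic summation in \eqref{eq:flat} gives, for $y\in\cY$,
\be\label{eq:window}
\begin{gathered}
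k\le Cr^3,\qquad \Tr|G_1|\le CW\log W,\\
|G_1y|^2\le C\eta_1^{-1}|y|_\Sigma^2,\qquad |Py|^2\asymp\eta_1|y|_\Sigma^2 .
\end{gathered}
\ee
For the last lower bound, note that the eigenvalues outside the window contribute at most $(C/C_1)|y|_\Sigma^2$ to \eqref{eq:flat} at $\eta=\eta_1$. We also have
\be\label{eq:direct}
|u^TG_1v|\le C(\log W)\,|u|_\Sigma|v|_\Sigma,\qquad v\in\cV .
\ee
Indeed, $u^T(\Sigma-\ii)^{-1}v=0$ because $\Sigma$ is split. The resolvent identity then gives $|u^T(M_1-\ii)^{-1}v|\le C|u|_\Sigma|v|_\Sigma$. At an eigenvalue $\lambda$, the operators $G_1$ and $(M_1-\ii)^{-1}$ differ by at most $C(|\lambda|+\eta_1)^{-1}(1+|\lambda|)^{-1}$. Now \eqref{eq:direct} follows from \eqref{eq:flat} and the Cauchy--Schwarz inequality.

\paragraph{\it Size reduction}
We take the Schur complement of $M$ onto $\ran P$. The matrix $\Xi'=\Xi-P\Xi P$ is independent of $P\Xi P$, which is a GOE matrix on $\ran P$. Let $P'$ be the orthogonal projection onto $\ran P\oplus G_1\cY$, and put $\Lambda=|G_1|+\eta_1^{-1}P'$. Then
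\[
\E\|\Lambda^{1/2}\Xi'\Lambda^{1/2}\|_{HS}^2\le\E\|\Lambda^{1/2}\Xi\Lambda^{1/2}\|_{HS}^2\le2\sigma^2(\Tr\Lambda)^2=o(1).
\]
So with probability $1-o(1)$, a Neumann series defines $T=\Xi'(1+G_1\Xi')^{-1}$ and gives $\|\Lambda^{1/2}T\Lambda^{1/2}\|=o(1)$. In particular,
\be\label{eq:T}
\|P'TP'\|=o(\eta_1).
\ee
Fix such a $\Xi'$. The compression of $M$ to $\ran(1-P)$ has inverse $G_2=G_1-G_1TG_1$. Block inversion gives
\be\label{eq:form}
y^TM^{-1}y'=y^TG_2y'+(Zy)^T\Theta^{-1}(Zy'),
\ee
where
\[
Z=P-PTG_1,\qquad \Theta=\Theta_0+P\Xi P,\qquad \Theta_0=P(M_1+T)P .
\]
By \eqref{eq:window} and \eqref{eq:T}, $\|\Theta_0\|\le C\eta_1$ and $|Zy|^2\asymp\eta_1|y|_\Sigma^2$ on $\cY$. Moreover, \eqref{eq:direct} holds with $G_2$ in place of $G_1$. Only the $k\times k$ Gaussian matrix $\Theta$ is still random.

\paragraph{\it Change of variables}
Let $\pi$ be the projection of $\cY$ onto $\R u$ along $\cV$. It is orthogonal for $|\cdot|_\Sigma$, because $\Sigma$ is split. Define an operator $\hat\pi$ and a symmetric operator $U$ on $\ran P$ by
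\[
\hat\pi Zy=Z\pi y,\qquad (Zy)^TU(Zy')=(\pi y)^TG_2(y'-\pi y')+(y-\pi y)^TG_2(\pi y')
\]
for $y,y'\in\cY$, both being zero on $(Z\cY)^\perp$. The preceding bounds give $\|\hat\pi\|\le C$ and $\|U\|\le C\eta_1^{-1}\log W$. With $h=1+\delta\hat\pi$, set
\[
\Phi(\Theta)=(h^T\Theta^{-1}h+\delta U)^{-1}=\tilde\Theta(1+\delta U\tilde\Theta)^{-1},\qquad\tilde\Theta=h^{-1}\Theta(h^{-1})^T .
\]
By \eqref{eq:form}, replacing $\Theta$ by $\Phi(\Theta)$ turns $(Q,f)$ into $(Q,(1+\delta)f)$. It remains to compare the laws of $\Theta$ and $\Phi(\Theta)$.

The ball $\|\Theta-\Theta_0\|\le\eta_1$ has probability $1-o(1)$, since $\sigma k=o(\eta_1)$. On this ball, $\|\Phi(\Theta)-\Theta\|\le C\delta\eta_1\log W$. The derivative of $\Phi$ differs there from the identity by at most $C\delta\log W$, as an operator for the Hilbert--Schmidt norm. Thus $\Phi$ is injective on the ball, and its Jacobian is $1+O(k^2\delta\log W)=1+o(1)$.

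The density of $\Theta$ is proportional to $\exp(-\|\Theta-\Theta_0\|_{HS}^2/(4\sigma^2))$. Under $\Phi$ the exponent changes by at most
\[
Ck\delta\eta_1^2\sigma^{-2}\log W\le Cr^{-1}\log^5W=o(1).
\]
The two laws are therefore at total variation distance $o(1)$. \qed

\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{lem:rank}]
Number the blocks of the link $I$ by $1,\dots,b$. By \eqref{eq:crude} we may assume that $\|G_I\|\le W^{10}$. Close $H_I$ into a ring $T$ by an auxiliary matrix. Put $z=E+\ii\eta_0$ and $F=-\ii\eta_0(T-z)^{-1}$.

The last block column $\Phi=G_I(\cdot,b)$ satisfies $(T-E)\Phi=\Omega$, where $\Omega$ is supported on blocks $1,b$ and $\|\Omega\|\le CW^{10}$. For each fixed $p$ it follows that
\[
\Phi=F^p\Phi+\sum_{j=0}^{p-1}F^j(T-z)^{-1}\Omega .
\]
By Theorem \ref{thm:ER}, the sum is smaller than any power of $W$ on the two middle blocks, because $pW^{\eps/2}\eta_0^{-1/2}\ll b$.

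By the same theorem, $T$ has at most $CbW\cdot W^\eps\eta_0\le r$ eigenvalues within $W^\eps\eta_0$ of $E$. On the remaining spectral subspace, $\|F^p\|\le W^{-p\eps}$. For large $p$, the restriction of $\Phi$ to the middle blocks is thus within $W^{-220}$ of a matrix of rank at most $r$.

Let $\chi$ be the projection onto the first half of $I$. Then $G_I[H_I,\chi]G_I=\chi G_I-G_I\chi$, so
\[
G_I(1,b)=G_I(1,\cdot)\,[H_I,\chi]\,\Phi .
\]
The commutator is bounded and is supported on the two middle blocks. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:meso}]
We use the cumulant expansion \cite{KKP}, keeping track of the norm $|\cdot|_\Sigma$. Normalize $|y|_\Sigma=|y'|_\Sigma=1$. In this proof, $\lesssim$ allows absolute powers of $1/\im w$ and of $\log W$. All fixed moments of $\|Y\|$ and of $\sqrt W\max|Y_{ij}|$ are $\lesssim1$.

Put $R=(\Sigma-\omega)^{-1}$. Expanding around $(\Sigma-\ii)^{-1}$ gives
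\[
|Gy|\lesssim1+\|Y\|,\qquad|Ry|\lesssim1 .
\]
If $\tilde G$ is obtained by changing $Y_{ij}=Y_{ji}$ by $\theta$, then
\be\label{eq:one}
|\tilde Gy-Gy|\lesssim|\theta|\big(|(Gy)_i|+|(Gy)_j|\big),
\ee
and
\[
|y^T(\tilde G-G)y'|\le|\theta|\big(|(\tilde Gy)_i||(Gy')_j|+|(\tilde Gy)_j||(Gy')_i|\big).
\]
We square, insert \eqref{eq:one}, and sum over $i\le j$. The Efron--Stein inequality gives $\operatorname{Var}(y^TGy')\lesssim W^{-1}$. In particular, $\operatorname{Var}\av G\lesssim W^{-1}$.

For the mean, start from $G-R=-R(Y+s^2\E\av G)G$. Expand $(Gy')_j$ to first order in $Y_{ij}$ in each term $\E[Y_{ij}(Gy')_j]$. This gives
\[
\E(Ry)^TYGy'=-s^2\,\E\big[\av G(Ry)^TGy'\big]-\frac{s^2}\nu\,\E(Ry)^TG^2y'+\mathcal E .
\]
By \eqref{eq:one}, the diagonal terms and the Taylor remainders satisfy
\[
|\mathcal E|\lesssim W^{-1}+W^{-3/2}\,\E\sum_{i,j}|(Ry)_i|\big(|(Gy')_i|+|(Gy')_j|\big)\lesssim W^{-1/2}.
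\]
The term with $G^2$ is $\lesssim W^{-1}$. Replacing $\av G$ by its mean costs $\lesssim W^{-1/2}$. Hence $|\E y^T(G-R)y'|\lesssim W^{-1/2}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:regular}]
Let $J=\lceil t^{-3/5}\rceil$ and $S=S_i$. Restrict $H-E$ to $I_{i-1}\cup S\cup I_i$. Let $H'$ be its Schur complement onto $S$ and the $J$ blocks on either side. It differs from the restriction of $H-E$ only in its two extreme diagonal blocks. Let $g_w$ be the restriction of $(H'-w)^{-1}$ to $S$. Then
\[
g_w=(X_i+\Sigma(w)-w)^{-1},
\]
where $\Sigma(w)$ is independent of $X_i$, $\im\Sigma(w)\le0$, and $\Sigma(0)=\Sigma_i$. Put $R_w=(\Sigma(w)-w-\omega_0)^{-1}$, so that $\|R_w\|\le C$.

Since $J\gg W^{\eps/2}t^{-1/2}$, \eqref{eq:local} gives $\av{g_{\ii t}}=m+O(t)$ overwhelmingly. The same then holds for the expectation of $\av{g_{\ii t}}$ given $\Sigma(\ii t)$. Applying \eqref{eq:pastur} conditionally, we obtain
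\be\label{eq:att}
\E|\av{R_{\ii t}}-m|\le Ct .
\ee

To pass from $w=\ii t$ to $w=0$, let $\eta=t^{4/5}$. Each diagonal block of $(H'-\ii\eta)^{-1}$ is a matrix $G$ as in Lemma \ref{lem:meso}, with $s^2=1/3$ and an independent background. Conditionally on that background, \eqref{eq:pastur} gives $\im\E\av G\le3/\im\E\av G+1$. Hence $\im\E\av G\le C$.

Two bounds follow. First, the expected number of eigenvalues of $H'$ in $[-\eta,\eta]$ is at most $C\eta JW\le Ct^{1/5}W$. Second, the other eigenvalues contribute to $g_0-g_{\ii t}$ a matrix of trace norm at most $2(t/\eta)\im\Tr g_{\ii\eta}$. Its expectation is also at most $Ct^{1/5}W$.

With $V=X_i+\omega_0$ we have
\[
R_0-R_{\ii t}=(1+R_0V)(g_0-g_{\ii t})(1+VR_{\ii t}).
\]
The outer factors are overwhelmingly bounded. So $R_0-R_{\ii t}$ is a matrix of bounded norm that is the sum of a matrix of small rank and a matrix of small trace norm. This gives $\E|\av{R_0}-\av{R_{\ii t}}|\le Ct^{1/5}$. Together with \eqref{eq:att} we get $\E\Delta(\Sigma_i)\le Ct^{1/5}$, and Markov's inequality completes the proof.
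\end{proof}

\end{document}
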